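\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem{corollaryA}[theoremA]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem*{Def}{Definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\tb}{tb}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\sel}{sl}
\DeclareMathOperator{\fr}{fr}
\newcommand{\TB}{\overline{\tb}}
\newcommand{\SL}{\overline{\sel}}

\title[Maximizing tb and sl together]{Thurston--Bennequin and self-linking numbers cannot always be maximized together}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Legendrian knots, self-linking number, arc index, braid index, quasipositive surfaces}
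\subjclass[2020]{57K10, 57K33}

\begin{document}

\begin{abstract}
We construct prime alternating knots for which no Legendrian representative of maximal Thurston--Bennequin number has a transverse push-off of maximal self-linking number. The gap can be arbitrarily large, and it persists arbitrarily far below the maximal Thurston--Bennequin number. As applications, we obtain knots for which no minimal grid diagram yields a minimal braid, and alternating knots with non-destabilizable Legendrian representatives at arbitrary depth in the mountain range.
\end{abstract}
\maketitle

\section*{Introduction}
The classical invariants of Legendrian and transverse knots in the standard contact three-sphere are bounded above in each knot type $K$. This defines the maximal Thurston--Bennequin number $\TB(K)$ and the maximal self-linking number $\SL(K)$. Since every transverse knot is a push-off of a Legendrian knot,
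\[
\SL(K)=\max\{\tb(L)+|\rot(L)| \mid L \text{ is a Legendrian representative of } K\}.
\]

These two invariants determine the arc index $\alpha(K)$ and the braid index $b(K)$. Writing $K^*$ for the mirror image, Dynnikov and Prasolov \cite{DP} proved
\begin{equation}\label{eq:DP}
\alpha(K)=-\TB(K)-\TB(K^*),\qquad 2b(K)=-\SL(K)-\SL(K^*),
\end{equation}
which answered the two questions in \cite{Ng12}. The second formula is also due to LaFountain and Menasco \cite{LM}. So minimal grid diagrams maximize $\tb$, and minimal braids maximize $\sel$. A grid diagram encodes both a Legendrian knot and a braid, which leaves the question of whether the two optima are compatible: \emph{does every knot have a Legendrian representative that attains both $\TB$ and $\SL$?}

\subsection*{Main results}
The answer is no, even up to a bounded error in both invariants.

\begin{theoremA}\label{thm:A}
For every $k\geq 1$ there is a prime alternating knot $K$ such that all Legendrian representatives $L$ of $K$ with $\tb(L)\geq \TB(K)-k$ satisfy
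\[
\tb(L)+|\rot(L)|\leq \SL(K)-2k.
\]
\end{theoremA}

The answer is yes for any knot type in which every Legendrian representative destabilizes to one with maximal $\tb$, for example torus knots \cite{EH01} and twist knots \cite{ENV}. Non-destabilizable Legendrian knots with non-maximal $\tb$ were first found by Etnyre and Honda \cite{EH05}. There are further examples among cables \cite{ELT} and small non-alternating knots \cite{CN,SV}, and mountain ranges are known to have non-maximal peaks; see the survey \cite{Et25}. Theorem~\ref{thm:A} requires more, namely a peak lying outside the cone $\tb+|\rot|\leq\mathrm{const}$ determined by the highest peaks. To our knowledge, no such example was known.

Our knots are described by Seifert graphs.

\begin{Def}
For odd $q\geq 3$, let $G_q$ be the following plane bipartite graph. Its vertices are $v_i$ for $i\in\Z/2q$. The vertices $v_{i-1}$ and $v_i$ are joined by three parallel edges, the $i$-th \emph{bundle}. One further edge, the \emph{diagonal}, joins $v_0$ to $v_q$.

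For odd $N\geq 1$, let $K(q,N)$ be the knot given by the special alternating diagram whose Seifert graph arises from $G_q$ by replacing each edge with a path of $N$ negative edges.
\end{Def}

Theorem~\ref{thm:A} follows from our second main result by taking $q$ large.

\begin{theoremA}\label{thm:B}
Let $q\geq 3$ be odd and let $k\geq 0$. For all sufficiently large odd $N$, the following hold for $K=K(q,N)$ and $\lambda=4q+1-(6q+1)(N+1)$.
\begin{enumerate}
\item $\SL(K)\geq \lambda+q-1$.
\item Every Legendrian representative $L$ of $K$ with $\tb(L)\geq\TB(K)-k$ satisfies $\tb(L)+|\rot(L)|\leq \lambda+18+41k$.
\end{enumerate}
\end{theoremA}

The constants are not optimized. We do not give a numerical value for the threshold on $N$, which depends on a minimum over a large finite set of graphs (see Lemma~\ref{lem:classes}).

\subsection*{Applications of Theorem~\ref{thm:A}}
A grid diagram is turned into a braid by choosing one of the four directions and rerouting the segments that point in that direction through infinity \cite{Cr,NT}. Applied to minimal grid diagrams, this procedure can miss the braid index by any amount.

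\begin{corollaryA}\label{cor:C}
For every $k\geq 1$ there is a prime alternating knot $K$ such that every braid obtained from a grid diagram of $K$ of size at most $\alpha(K)+k$ has at least $b(K)+k$ strands.
\end{corollaryA}

The non-destabilizable examples cited above are all non-alternating. The phenomenon occurs for alternating knots too.

\begin{corollaryA}\label{cor:D}
For every $k\geq 1$ there is a hyperbolic alternating knot $K$ with a Legendrian representative $L$ such that $\tb(L)<\TB(K)-k$, and such that no Legendrian representative of $K$ has invariants $(\tb(L)+1,\rot(L)\pm1)$. In particular, $L$ does not destabilize.
\end{corollaryA}

\subsection*{Approach to proofs}
Following Rudolph \cite{Ru92}, a Seifert surface is \emph{quasipositive} if it embeds incompressibly in the fiber surface of a positive torus link. This property passes to incompressible subsurfaces. Our starting point is the criterion of Feller, Lewark and Lobb \cite[Theorem~B]{FLL}:
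\begin{enumerate}[label=(Q)]
\item\label{Q} The surface produced by Seifert's algorithm is quasipositive exactly when each cycle of the Seifert graph has more positive than negative edges.
\end{enumerate}
The Seifert surface of $K(q,N)$ is far from quasipositive. We apply \ref{Q} to other twistings of the same surface, and use the outcome twice.

First, a quasipositive twisting gives a transverse representative of $K(q,N)$, at a cost of $2$ in self-linking number for each full twist that has to be put back. All cycles through the diagonal are long, so \ref{Q} allows many negative crossings to remain on the diagonal. This proves part (1) of Theorem~\ref{thm:B}. The saving is of the kind measured by the index of Murasugi and Przytycki \cite{MP}.

Second, the mirror image of a quasipositive twisting constrains the dividing set of \emph{any} Legendrian representative. Playing a knot off against its mirror image is the idea behind Matsuda's inequality \cite{Ma}, and testing a dividing set against curves is standard in convex surface theory \cite{Ka,EH01}. Here the two combine to give a bound that depends only on the homology class of the curve. With a theorem of Alexeev and Brunyate \cite{AB} from the theory of quadratic forms, this bound recovers $G_q$ from the dividing set without any bypass analysis. A count then shows that the saving on the diagonal is unavailable when $\tb$ is close to maximal.

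\subsection*{Outline of the paper}
Part (1) of Theorem~\ref{thm:B} is Proposition~\ref{prop:transverse} in Section~\ref{sec:transverse}. Part (2) takes three steps. Section~\ref{sec:dividing} attaches a graph to a Legendrian representative, Section~\ref{sec:recover} determines the structure of that graph, and Section~\ref{sec:count} carries out the count. Theorem~\ref{thm:A} and the corollaries are deduced in Section~\ref{sec:applications}.

\section{Transverse representatives}\label{sec:transverse}
Throughout, $q\geq3$ and $N\geq 2q$ are odd, and $K$ and $\lambda$ are as in Theorem~\ref{thm:B}. In this section we establish the lower bound.

\begin{proposition}\label{prop:transverse}
We have $\SL(K)\geq\lambda+q-1$.
\end{proposition}

Write $G=G_q$, and let $E$ be its set of edges, oriented arbitrarily. The graph $G$ has $2q$ vertices, $6q+1$ edges and $4q+3$ faces. By a \emph{cycle} we always mean an embedded one. There are three kinds of cycles in $G$:
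\begin{itemize}
\item \emph{bigons}, of length $2$;
\item \emph{diagonal cycles}, which contain the diagonal and have length $q+1$;
\item \emph{rim cycles}, which use one edge of each bundle and have length $2q$.
\end{itemize}

A \emph{weighting} $w$ assigns an odd integer $w_e$ to each $e\in E$. We write $w(C)$ for the total weight of a cycle $C$, and use integers to denote constant weightings. Thicken $G$ in the plane to a union of disks and bands. Give the band of $e$ exactly $|w_e|$ half twists, whose crossings have the sign of $w_e$, and call the result $\Sigma(w)$. This is the surface produced by Seifert's algorithm from a diagram whose Seifert graph is a subdivision of $G$.

All the $\Sigma(w)$ are embeddings of one abstract surface $\Sigma$, with spine $G$ and $\chi(\Sigma)=-4q-1$. The surface $\Sigma(-w)$ is the mirror image of $\Sigma(w)$, and lowering $w_e$ by $2$ inserts a right-handed full twist into the band of $e$. The boundary of $\Sigma$ is connected. Indeed, replacing each bundle by a single band does not change how the strands are joined, and it leaves a pretzel diagram with three odd parameters. By definition, $K=\partial\Sigma(-N)$.

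For $h\in H_1(\Sigma)=H_1(G)$, let $h_e$ be the coefficient of $e$. A simple closed curve $\gamma\subset\Sigma$ of class $h$ determines a knot $\gamma_w\subset\Sigma(w)$. Counting crossings with a parallel copy, one half twist at a time, shows that its surface framing is
\begin{equation}\label{eq:framing}
\fr(\gamma_w)=-\tfrac12\sum_{e\in E}w_eh_e^2 .
\end{equation}

For a reduced alternating diagram, $\TB$ equals the writhe minus the number of circles obtained by smoothing positive crossings compatibly with the orientation and negative crossings the other way \cite{Ng05,Kal}. For our diagram these circles correspond to the faces of $G$, so
\begin{equation}\label{eq:TB}
\TB(K)=-N(6q+1)-(4q+3).
\end{equation}

We need two kinds of weightings. Let $w^0$ be $2-q$ on the diagonal and $1$ elsewhere. For a rim cycle $C$, let $w^C$ be $3-2q$ on one edge of $C$, $1$ on the other edges of $C$, and $N$ off $C$. Then $w^0$ gives weight $2$ to all bigons and all diagonal cycles, and $w^C(C)=2$.

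\begin{lemma}\label{lem:qp}
The surfaces $\Sigma(w^0)$ and $\Sigma(w^C)$ are quasipositive.
\end{lemma}
\begin{proof}
Rim cycles have $w^0$-weight $2q$. A cycle other than $C$ has an edge off $C$, so its $w^C$-weight is at least $N+3-2q>0$. Thus \ref{Q} applies in both cases.
\end{proof}

\begin{remark}
These two cases can also be checked by hand, the second for large $N$, which is all we use. For $w^0$, join the disks of $v_i$ and $v_{-i}$ for $0<i<q$ by flat bands across the face bounded by a rim cycle. The new surface consists of the diagonal and a chain of $q$ bundles of six positive bands each. It arises from a positive Hopf band by plumbing positive Hopf bands, so it is quasipositive, and it contains $\Sigma(w^0)$ incompressibly. These are the moves of \cite[Section~1]{FLL}.

For $w^C$, the annulus along $C$ is a positive Hopf band, and hence the ribbon of a Legendrian unknot. Attach the remaining edges as Legendrian arcs, and stabilize each until its ribbon has $N$ half twists. Ribbons of Legendrian graphs are quasipositive \cite{BI}.
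\end{remark}

We use the Legendrian realization principle in the following form \cite{Ho,Et06}. Let a closed curve, or a graph without leaves, lie in a convex surface and be transverse to the dividing set $\Gamma$. If every component of its complement meets $\Gamma$, then it becomes Legendrian after an isotopy through convex surfaces. A closed curve $\gamma$ realized in this way has $\tb(\gamma)=\fr(\gamma)-\frac12|\gamma\cap\Gamma|$.

\begin{lemma}\label{lem:twist}
Let $\Sigma(w)$ be quasipositive and let $n_e\geq0$ be integers. Then $\partial\Sigma(w-2n)$ has a transverse representative with $\sel=-\chi(\Sigma)-2\sum_e n_e$.
\end{lemma}
\begin{proof}
Embed $\Sigma(w)$ in the fiber of a positive torus link. This open book supports the standard contact structure, and two of its pages form a convex surface divided by the binding. Since $\partial\Sigma$ is connected, so is the complement of $G$. We may therefore make $G$ Legendrian, disjoint from the dividing set. Then $\Sigma(w)$ is isotopic to the ribbon of $G$, whose boundary is a transverse knot with $\sel=-\chi(\Sigma)$; see \cite{BI}.

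Near an interior point of an edge $e$, choose coordinates in which the contact form is $dz-y\,dx$, the edge is the $x$-axis, and the ribbon is $\{z=0,\ |y|\leq4\epsilon\}$. After rescaling $x$ and $z$, the chart is as long in the $x$-direction as we like. Take $\epsilon$ small, and replace the two boundary strands by
\[
t\mapsto\bigl(t,\ \pm\epsilon(3\cos\theta(t)-1),\ \pm3\epsilon\sin\theta(t)\bigr).
\]
Here $\theta$ increases from $\pi$ to $\pi+2\pi n_e$, with $0\leq\theta'\leq1$ everywhere and $\theta'=1$ wherever $\cos\theta\geq0$. On the tangent vectors, the contact form takes the values $\pm\epsilon(1+3(\theta'-1)\cos\theta)$. So both strands are positively transverse when the second is oriented backwards. They bound a band with $n_e$ right-handed full twists about $e$.

The self-linking number is the linking number with the push-off along a trivialization of the contact planes, which we may take to be $\partial_y$ in the chart. The old strands are homotopic to the new ones through graphs over the $x$-axis, which are never tangent to $\partial_y$. This homotopy makes $n_e$ crossing changes from positive to negative. Hence $\sel$ drops by $2n_e$.
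\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:transverse}]
Apply Lemma~\ref{lem:twist} with $w=w^0$ and $2n_e=N+w^0_e$. Then $2\sum_e n_e=(6q+1)(N+1)-(q-1)$.
\end{proof}

\section{The graph of a dividing set}\label{sec:dividing}
We now attach a graph to each Legendrian representative of $K$. If $H$ is a spine of $\Sigma$ and $h\in H_1(\Sigma)=H_1(H)$, let $\|h\|$ be the sum of the absolute values of the coefficients of $h$ on the edges of $H$. If $H$ is bipartite with a chosen color class $Y$, then for a subgraph $Z\subset H$ we put
\[
\delta(Z)=\#\{\text{edges of }Z\}-\#\{\text{vertices of $Z$ in }Y\}.
\]

\begin{proposition}\label{prop:graph}
For every Legendrian representative $L$ of $K$ there is a bipartite spine $H$ of $\Sigma$ with $-\tb(L)$ edges, and a color class $Y$ of $H$, such that:
\begin{enumerate}
\item $\tb(L)+|\rot(L)|=4q+1-2\delta(H)$.
\item If $w\leq N$ is a weighting with $\Sigma(w)$ quasipositive, then every non-zero $h\in H_1(\Sigma;\Z)$ satisfies
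\[
\|h\|\geq4+\sum_{e\in E}(N-w_e)|h_e|.
\]
If moreover $\sum_ew_eh_e^2$ is divisible by $4$, the constant $4$ can be replaced by $6$.
\end{enumerate}
\end{proposition}

Since $\tb(L)<0$ by \eqref{eq:TB}, we may isotope $\Sigma(-N)$ to a convex surface with boundary $L$. Its dividing set $\Gamma$ contains exactly $-\tb(L)$ arcs and, by tightness, no closed curve bounding a disk. It cuts the surface into regions $R_\pm$ with $\rot(L)=\chi(R_+)-\chi(R_-)$. For these facts see \cite{Ka,Ho,EH01}.

The main estimate uses the concordance invariant $\tau$, which is additive and changes sign under mirroring. We need three further facts.
\begin{enumerate}[label=(\roman*)]
\item\label{f1} A quasipositive annulus with core $J$ has framing at most $\TB(J)$ \cite{Ru95}.
\item\label{f2} $\TB(J)\leq2\tau(J)-1$ for all knots $J$ \cite{Pl}.
\item\label{f3} If $J'$ arises from $J$ by a right-handed full twist on a collection of strands with algebraic count $d$, then $2\tau(J')\leq2\tau(J)+d^2-|d|$.
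\end{enumerate}
For \ref{f3}, note that $J'\#-J$ bounds a disk in the punctured $\overline{\mathbb{CP}}{}^2$ representing $d$ times a generator. The adjunction inequality \cite[Theorem~1.1]{OS} then gives $2\tau(J'\#-J)+|d|-d^2\leq0$.

\begin{lemma}\label{lem:curve}
Let $\gamma\subset\Sigma$ be a homotopically non-trivial simple closed curve of class $h$, transverse to $\Gamma$, such that every component of $\Sigma\setminus\gamma$ meets $\Gamma$. Let $w$ be as in Proposition~\ref{prop:graph}. Then
\[
|\gamma\cap\Gamma|\geq4+\sum_e(N-w_e)|h_e|,
\]
and $4$ can be replaced by $6$ if $\sum_ew_eh_e^2$ is divisible by $4$.
\end{lemma}
\begin{proof}
A neighborhood of $\gamma_w$ in $\Sigma(w)$ is incompressible, hence quasipositive. By \ref{f1} and \ref{f2}, $\fr(\gamma_w)\leq2\tau(\gamma_w)-1$. Taking mirror images gives
\[
2\tau(\gamma_{-w})\leq\fr(\gamma_{-w})-\kappa
\]
with $\kappa=1$. If $\sum_ew_eh_e^2$ is divisible by $4$, then the framing is even by \eqref{eq:framing}, and we may take $\kappa=2$.

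We pass from $\Sigma(-w)$ to $\Sigma(-N)$ by inserting $(N-w_e)/2$ right-handed full twists into the band of each $e$. Each such twist raises the framing by $h_e^2$, and by \ref{f3} it raises $2\tau$ by at most $h_e^2-|h_e|$. Therefore
\[
2\tau(\gamma_{-N})\leq\fr(\gamma_{-N})-\kappa-\tfrac12\sum_e(N-w_e)|h_e|.
\]
On the other hand, Legendrian realization and \ref{f2} give
\[
\fr(\gamma_{-N})-\tfrac12|\gamma\cap\Gamma|\leq2\tau(\gamma_{-N})-1 .
\]
Together these yield $|\gamma\cap\Gamma|\geq 2\kappa+2+\sum_e(N-w_e)|h_e|$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:graph}]
We first show that every component $R$ of $\Sigma\setminus\Gamma$ is a disk. Each boundary component of $R$ meets $\Gamma$, because $\partial\Sigma$ is connected and meets $\Gamma$.

If $R$ has positive genus, let $\gamma$ be a non-separating curve in $R$. If $R$ has several boundary components, let $\gamma$ be parallel to one of them. In the second case $\gamma$ does not bound a disk in $\Sigma$, since such a disk would contain a closed component of $\Gamma$. In both cases $\gamma$ is disjoint from $\Gamma$ and satisfies the hypotheses of Lemma~\ref{lem:curve}, which is a contradiction for $w=w^0$.

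So all regions are disks, and $\Gamma$ consists of $m=-\tb(L)$ arcs. Let $H\subset\Sigma$ be the dual graph, with a vertex in each region and an edge crossing each arc. It is a spine of $\Sigma$, and it is bipartite with color classes given by $R_\pm$. Let $Y$ be the larger class and $X$ the other one. Then $|X|+|Y|=m+\chi(\Sigma)$, and
\[
\tb(L)+|\rot(L)|=-m+|Y|-|X|=-\chi(\Sigma)-2(m-|Y|).
\]
This proves (1).

A cycle of $H$ is a curve satisfying the hypotheses of Lemma~\ref{lem:curve}, and its length is its number of intersections with $\Gamma$. So (2) holds for classes of cycles. Any other non-zero class is a sum of at least two oriented cycles of $H$ whose lengths add up to $\|h\|$. Adding their inequalities proves (2) for this class, even with the constant $8$.
\end{proof}

\section{Recovering the Seifert graph}\label{sec:recover}
From now on, fix $k\geq0$ and let $L$ satisfy $\tb(L)\geq\TB(K)-k$. By \eqref{eq:TB}, the number $m$ of edges of $H$ satisfies
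\begin{equation}\label{eq:m}
m\leq N(6q+1)+4q+3+k.
\end{equation}
We show that for large $N$ this forces $H$ to be $G$ with its vertices expanded into trees.

Suppose that $G'$ is obtained from $H$ by contracting a forest. Each cycle $C$ of $G'$ is the image of a unique cycle $\widehat C$ of $H$. With $|\cdot|$ denoting the number of edges, we define the \emph{slack} of $C$ as
\[
s(C)=|\widehat C|-N|C|-2.
\]

\begin{proposition}\label{prop:structure}
If $N$ is sufficiently large in terms of $q$ and $k$, then $H$ is planar and contains a forest whose contraction $G'$ is isomorphic to $G$. The forest can be chosen so that the following hold.
\begin{enumerate}[label=(\alph*)]
\item\label{a} The slack of every cycle of $G'$ is even and non-negative.
\item\label{b} Let $C,C'$ be cycles of $G'$, each a bigon or a diagonal cycle, with exactly one common vertex. Then $\widehat C$ and $\widehat C'$ have at most $1+\frac12(s(C)+s(C'))$ common edges.
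\end{enumerate}
\end{proposition}

An oriented edge of a graph defines a class in its first cohomology, its \emph{coedge}, which reads off the coefficient of a homology class on that edge. Let $a_e\in H^1(\Sigma;\Z)$ be the coedge of $e\in E$, so that $a_e(h)=h_e$. The classes $a_e$ are non-zero and distinct up to sign, since for $e\neq e'$ some cycle of $G$ contains $e$ but not $e'$.

\begin{lemma}\label{lem:classes}
If $N$ is sufficiently large in terms of $q$ and $k$, then every $a_e$ is, up to sign, a coedge of $H$.
\end{lemma}
\begin{proof}
Alexeev and Brunyate \cite[Section~5]{AB} proved that every graph has a \emph{strong edge-minimizing metric}. This is a positive definite quadratic form $Q$ on its real first cohomology such that $Q(a)\geq1$ for all non-zero integral classes $a$, with equality exactly when $\pm a$ is a coedge.

Contracting bridges and suppressing vertices of degree two does not change the set of non-zero coedges up to sign. After these operations, only finitely many connected graphs have first Betti number $4q+2$. Since a positive definite form takes a discrete set of values on a lattice, there is an $\eta>0$, depending only on $q$, with the following property. The graph $H$ has a strong edge-minimizing metric $Q$ for which $\sqrt{Q(a)}\geq1+\eta$ whenever $a\neq0$ is integral and $\pm a$ is not a coedge.

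By Proposition~\ref{prop:graph}(2) with $w=w^0\leq1$, we have
\[
\|h\|\geq(N-1)\sum_e|a_e(h)|
\]
for integral $h$. By homogeneity and continuity, this holds for all $h\in H_1(\Sigma;\R)$. Let $h$ be the centered Gaussian random vector for which $a(h)$ has variance $Q(a)$ for all $a$. The expectation of $|a(h)|$ is $\sqrt{2Q(a)/\pi}$. Every coedge of $H$ has $Q\leq1$, so taking expectations gives
\[
m\geq(N-1)\sum_e\sqrt{Q(a_e)}.
\]
If some $\pm a_e$ is not a coedge of $H$, then $m\geq(N-1)(6q+1+\eta)$. This contradicts \eqref{eq:m} as soon as $(N-1)\eta>10q+4+k$.
\end{proof}

For each $e\in E$, choose an oriented edge $\varepsilon_e$ of $H$ with coedge $a_e$. These edges are distinct.

\begin{lemma}\label{lem:planar}
The graph $H$ is planar.
\end{lemma}
\begin{proof}
Cut a surface along a proper arc with dual class $a$, and reglue it with a half twist. This changes the mod $2$ intersection form by $a\otimes a$. The surface $\Sigma$ arises from the planar thickening of $G$ by one such operation on each band, so its form is $\sum_ea_e\otimes a_e$.

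Now perform the operation on $\Sigma$ along the arcs of $\Gamma$ dual to the $\varepsilon_e$. The resulting surface still contains $H$, and its mod $2$ intersection form is zero. It therefore contains neither a M\"obius band nor a handle, so it is planar.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:structure}]
The edges of $H$ other than the $\varepsilon_e$ form a forest, because a class on which all $a_e$ vanish is zero. Let $G'$ be the result of contracting them. Under the bijection $e\leftrightarrow\varepsilon_e$, the graphs $G$ and $G'$ have the same first homology as a subgroup of $\Z^E$. Cycles are the minimal supports of non-zero classes, so $G$ and $G'$ have the same cycles as sets of edges.

In particular, the bundles are the classes of parallel edges in $G'$. Replace each bundle by one edge. We obtain a connected graph with exactly three cycles, each edge lying on two of them. This is a theta graph, and its branches have lengths $q$, $q$ and $1$. Hence $G'\cong G$. The kind of a cycle is determined by its length, so it is the same in $G$ and in $G'$.

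For a cycle $C$, choose $w=w^C$ if $C$ is a rim cycle and $w=w^0$ otherwise. Then $w(C)=2$, and Proposition~\ref{prop:graph}(2) gives $|\widehat C|\geq4+N|C|-2$. Both $|\widehat C|$ and $|C|$ are even. This proves \ref{a}.

In \ref{b}, the common edges of $\widehat C$ and $\widehat C'$ lie in the tree that contracts to the common vertex. So they form a path, of length $\mu$ say. Orient the two cycles so that they run along it in opposite directions, and let $h$ be their sum. Then $\sum_ew^0_eh_e^2=w^0(C)+w^0(C')=4$, and Proposition~\ref{prop:graph}(2) gives
\[
|\widehat C|+|\widehat C'|-2\mu=\|h\|\geq6+N(|C|+|C'|)-4.
\]
This rearranges to $2\mu\leq2+s(C)+s(C')$.
\end{proof}

\section{Legendrian representatives near the maximum}\label{sec:count}
By Proposition~\ref{prop:graph}(1), the next statement implies part (2) of Theorem~\ref{thm:B}.

\begin{proposition}\label{prop:count}
For $N$ as in Proposition~\ref{prop:structure},
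\[
2\delta(H)\geq(6q+1)(N+1)-18-41k.
\]
\end{proposition}

Label the vertices and bundles of $G'$ by an isomorphism with $G$. Let $T_i\subset H$ be the tree that contracts to $v_i$. Fix an embedding of $H$ in the sphere. It induces an embedding of $G'$ with the same faces.

The three edges of a bundle cut the sphere into three disks. The rest of $G'$ lies in one of them, since it stays connected when the two endpoints of the bundle are deleted. So two of the three bigons in each bundle bound faces. The remaining faces are those of a theta graph:
\begin{itemize}
\item a face $O$ bounded by a rim cycle;
\item a face $F_1$ bounded by a diagonal cycle through the bundles $1,\dots,q$;
\item a face $F_2$ bounded by a diagonal cycle through the bundles $q+1,\dots,2q$.
\end{itemize}
We identify faces with their boundary cycles in $G'$. An edge of $H$ lies on $\widehat F$ if and only if the face $F$ is on exactly one side of it. So each edge lies on at most two of the $\widehat F$, and \eqref{eq:m} gives
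\begin{equation}\label{eq:slack}
\sum_Fs(F)\leq2m-2N(6q+1)-2(4q+3)\leq2k.
\end{equation}
All terms of this sum are non-negative by \ref{a}.

We use the following properties of $\delta$, each immediate from the definition.
\begin{itemize}
\item $\delta(Z\cup Z')=\delta(Z)+\delta(Z')-\delta(Z\cap Z')$.
\item $\delta(Z)\leq0$ if $Z$ has no edges.
\item $\delta(Z)=\sum_{y\in Y\cap Z}(\deg_Zy-1)$, since every edge has exactly one end in $Y$.
\item $\delta(Z)\leq\delta(H)$, since $H$ has no isolated vertices.
\end{itemize}

Let $\Theta_i\subset H$ be the union of the cycles $\widehat C$ over the three bigons $C$ of the $i$-th bundle. It is a theta graph, with one branch vertex in $T_{i-1}$ and one in $T_i$. Put $Z=\bigcup_i\Theta_i$ and $P=\widehat F_1\cap\widehat F_2$. The subgraph $P$ is a path, consisting of the edge over the diagonal together with a segment in each of $T_0$ and $T_q$. We estimate $Z$ and $P$ separately.

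\begin{lemma}\label{lem:bundles}
We have $\delta(Z)\geq3q(N+1)-12k$.
\end{lemma}

\begin{lemma}\label{lem:diagonal}
We have $|P|\geq N-15-17k$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:count}, assuming the lemmas]
Every edge of $\Theta_i$ lies on two of its three cycles, and hence on $\widehat F$ for a bigon face $F$. Such an edge cannot also lie on both $\widehat F_1$ and $\widehat F_2$. So $Z\cap P$ has no edges. At most $\frac12|P|+1$ vertices of $P$ are in $Y$, so $2\delta(P)\geq|P|-2$. Therefore
\[
2\delta(H)\geq2\delta(Z)+2\delta(P)\geq6q(N+1)-24k+(N-15-17k)-2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:bundles}]
Let $s_i$ be the sum of the slacks of the two bigon faces of the $i$-th bundle, and let $t_i$ be the slack of its third bigon. Only the $s_i$ are controlled by \eqref{eq:slack}. Call a branch vertex of $\Theta_i$ \emph{marked} if it lies in $Y$ and $t_i>0$. Let $z_i$ be the number of marked branch vertices of $\Theta_i$.

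\textbf{Step 1.} We claim that
\begin{equation}\label{eq:theta}
\delta(\Theta_i)\geq\tfrac32(N+1)+z_i.
\end{equation}
Let $y_i\in\{0,1,2\}$ be the number of branch vertices of $\Theta_i$ in $Y$. Summing degrees over $Y$ shows that $|\Theta_i|\equiv y_i \pmod 2$ and $\delta(\Theta_i)=\frac12(|\Theta_i|+y_i)$. Summing the lengths of the three cycles shows that $|\Theta_i|=3(N+1)+\frac12(s_i+t_i)$.

This gives \eqref{eq:theta} when $t_i=0$. If $t_i>0$, then $|\Theta_i|-3(N+1)$ is positive and has the parity of $y_i$. So it is at least $y_i=z_i$, and \eqref{eq:theta} follows again.

\textbf{Step 2.} The intersection $S_i=\Theta_i\cap\Theta_{i+1}$ lies in $T_i$. Let $z_i'$ be the number of indices $j\in\{i,i+1\}$ for which the branch vertex of $\Theta_j$ in $T_i$ is marked. We claim that
\begin{equation}\label{eq:overlap}
\delta(S_i)\leq z_i'+3(s_i+s_{i+1}).
\end{equation}

Suppose first that $s_i+s_{i+1}>0$, so that $s_i+s_{i+1}\geq2$. Each edge of $S_i$ lies on a bigon face of each of the two bundles. Applying \ref{b} to the four pairs of such faces gives
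\[
\delta(S_i)\leq|S_i|\leq4+s_i+s_{i+1}\leq3(s_i+s_{i+1}).
\]

Now suppose that $s_i=s_{i+1}=0$. Consider a vertex $y\in Y\cap S_i$ and a pair of edges of $S_i$ at $y$. By \ref{b}, this pair cannot lie on a cycle of slack zero in both $\Theta_i$ and $\Theta_{i+1}$. Choose $j\in\{i,i+1\}$ such that it lies on no cycle of slack zero in $\Theta_j$.

If $y$ had degree two in $\Theta_j$, the pair would lie on two cycles of $\Theta_j$. One of these would be a face, of slack zero. So $y$ is a branch vertex of $\Theta_j$, the pair is the one lying on the third bigon, and $t_j>0$. Thus $y$ is a marked branch vertex of $\Theta_j$, and $j$ determines the pair.

A vertex of degree $d$ has $\binom d2\geq d-1$ pairs of edges. Summing over $y$ gives $\delta(S_i)\leq z'_i$, which completes the proof of \eqref{eq:overlap}.

\textbf{Step 3.} Only consecutive $\Theta_i$ meet, and no three have a common point. Moreover, $\sum_iz_i=\sum_iz_i'$. Hence \eqref{eq:theta}, \eqref{eq:overlap} and \eqref{eq:slack} give
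\[
\delta(Z)=\sum_i\delta(\Theta_i)-\sum_i\delta(S_i)\geq3q(N+1)-6\sum_is_i\geq3q(N+1)-12k.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:diagonal}]
The cycle $O$ and the diagonal cut the sphere into the face $O$ and two disks $D_1,D_2$. Their boundaries are diagonal cycles $C_1,C_2$. The disk $D_1$ consists of $F_1$ and the bigon faces of the bundles $1,\dots,q$, and likewise for $D_2$.

Let $\mu$ be the number of edges of $H$ having a face of $D_1$ on one side and a face of $D_2$ on the other. Every other edge of $\widehat C_1$ or $\widehat C_2$ has $O$ on one side, so
\[
|\widehat C_1|+|\widehat C_2|=|\widehat O|+2\mu.
\]
By \ref{a} we have $|\widehat C_j|\geq N(q+1)+2$, and by \eqref{eq:slack} we have $|\widehat O|\leq2qN+2+2k$. Hence $\mu\geq N+1-k$.

Each of these $\mu$ edges lies on $\widehat F\cap\widehat F'$ for faces $F\subset D_1$ and $F'\subset D_2$. These faces then share a vertex of $G'$, which must be $v_0$ or $v_q$. At each of these two vertices, each $D_j$ has three faces, namely $F_j$ and two bigons. So there are at most $16$ pairs other than $(F_1,F_2)$, and in each of them the two faces have exactly one common vertex. By \ref{b} and \eqref{eq:slack}, each such pair accounts for at most $1+k$ edges. The remaining edges lie on $P$, so
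\[
|P|\geq N+1-k-16(1+k).\qedhere
\]
\end{proof}

\section{Applications}\label{sec:applications}
We now deduce the remaining statements of the introduction from Theorem~\ref{thm:B}.

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Choose an odd $q\geq43k+19$, and then $N$ as in Theorem~\ref{thm:B}. If $L$ represents $K=K(q,N)$ and $\tb(L)\geq\TB(K)-k$, then
\[
\tb(L)+|\rot(L)|\leq\lambda+18+41k\leq\lambda+q-1-2k\leq\SL(K)-2k.
\]
The defining diagram of $K$ is alternating. It is reduced and prime, since one of its checkerboard graphs is a subdivision of $G$ and hence $2$-connected. It is not the standard diagram of a $(2,n)$-torus knot. By Menasco's results \cite{Me}, $K$ is prime and hyperbolic.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
Let $K$ be as in Theorem~\ref{thm:A}. A grid diagram of size $g\leq\alpha(K)+k$ determines Legendrian representatives $L$ of $K$ and $L^*$ of $K^*$ with $\tb(L)+\tb(L^*)=-g$; see \cite{Ma,Ng12}. By \eqref{eq:DP},
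\[
\tb(L)\geq-\alpha(K)-k-\TB(K^*)=\TB(K)-k.
\]
Let $\beta$ be a braid obtained from the grid diagram, with $n$ strands and writhe $\omega$. Its self-linking number $\omega-n$ equals $\tb(L)\pm\rot(L)$ by \cite{KN,NT}. So $\omega-n\leq\SL(K)-2k$. The mirror image of $\beta$ gives $-\omega-n\leq\SL(K^*)$. Adding the two inequalities and using \eqref{eq:DP} yields $n\geq b(K)+k$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:D}]
Let $K$ be the knot from the proof of Theorem~\ref{thm:A}. Among its Legendrian representatives with $\tb+|\rot|=\SL(K)$, choose one, $L$, with the largest $\tb$. Then $\tb(L)<\TB(K)-k$. A representative with invariants $(\tb(L)+1,\rot(L)\pm1)$ would have $\tb+|\rot|\geq\SL(K)$ and larger $\tb$, which is impossible.
\end{proof}

\begin{remark}
If one allows composite knots, the gap can grow linearly with the crossing number. Let $K$ be as in Theorem~\ref{thm:A} for $k=1$, and let $K_n$ be the connected sum of $n$ copies of $K$. Every Legendrian representative of $K_n$ is a connected sum of representatives of $K$, and both $\tb+1$ and $\rot$ are additive \cite{EH03}. If the sum has maximal $\tb$, then so does each summand. Hence every representative of $K_n$ with maximal $\tb$ has $\tb+|\rot|\leq\SL(K_n)-2n$.
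\end{remark}

\end{document}
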